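# Boundary values and uniqueness of bounded entropy solutions: isentropic gas dynamics and genuinely nonlinear 2×2 systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded entropy solution of the one-dimensional isentropic Euler equations has boundary values at almost every point of every Lipschitz curve. This holds for all $\gamma>1$, with vacuum allowed. We then show that such boundary values suffice for uniqueness: a bounded entropy solution whose initial datum is a small BV perturbation of a non-vacuum state is the Glimm–Bressan solution. No regularity, trace property or lower density bound is assumed. We prove the same uniqueness theorem for solutions of small amplitude of every genuinely nonlinear 2×2 system with a convex entropy.

## 1. Introduction

Gevirtz [Ge] asked what can be said about the boundary values of an *arbitrary* solution of a genuinely nonlinear 2×2 hyperbolic system. For classical solutions of a class of systems with orthogonal characteristics, he obtained nontangential limits outside a set of dimension less than one. He asked what happens for other systems, including those whose characteristic directions can merge.

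For solutions with shocks, the same question stands between existence and uniqueness. Compensated compactness gives solutions that are merely bounded, whereas the uniqueness theorems assume regularity along curves. We close this gap for small BV data.

### 1.1 Setting

Let $\gamma>1$, $\theta=\frac{\gamma-1}2$ and $\lambda=\frac{3-\gamma}{2(\gamma-1)}$, so that $\theta(2\lambda+1)=1$. The isentropic Euler equations for $U=(\rho,\rho u)$ are
$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=0,\qquad p=\theta^2\rho^\gamma/\gamma. \tag{1.1}$$
The characteristic speeds $\lambda_{1,2}=u\mp\theta\rho^\theta$ merge at vacuum. Let $\mathcal K_M$ be the compact convex set of states with $|u|+\rho^\theta\le M$, including the vacuum $(0,0)$.

For a state $V=(\rho,\rho u)$, put $I_V=(u-\rho^\theta,u+\rho^\theta)$ and
$$\chi_V(\xi)=c_\lambda\big(\rho^{2\theta}-(\xi-u)^2\big)^\lambda\,\mathbf 1_{I_V}(\xi),\qquad \psi_V(\xi)=\big(\theta\xi+(1-\theta)u\big)\chi_V(\xi),$$
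where $c_\lambda$ is chosen so that $\int\chi_V=\rho$. The weak entropy pairs are $\eta_g(V)=\int g\chi_V$ and $q_g(V)=\int g\psi_V$.

As in [LPT], an *entropy solution* is a measurable map $U$ into some $\mathcal K_M$ such that
$$\mu_g:=\partial_t\eta_g(U)+\partial_xq_g(U)\le0\qquad\text{for all smooth convex }g .$$
The choices $g=\pm1,\pm\xi$ give (1.1), and $g=\xi^2/2$ gives the energy inequality. An entropy solution on $\{t>0\}$ is weak-* continuous in $t\ge0$, and this defines $U(0)$. Entropy solutions exist for all data with values in $\mathcal K_M$ [DP, DCL, Ch, LPT, LPS].

We say that $U$, defined on $\Omega$, has *trace* $A$ at $P\in\partial\Omega$ if
$$\lim_{r\to0}r^{-2}\int_{\Omega\cap B_r(P)}|U-A|=0 .$$

Given a reference state $\bar U$, write $[V]=\|V-\bar U\|_\infty+\mathrm{TV}(V)$. For small $[V]$, let $S_tV$ be the Glimm–Bressan semigroup solution [BC, Br].

### 1.2 Previous results

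*Traces.* Vasseur [V2] proved a trace theorem for scalar laws. For (1.1) with vacuum, time continuity [V1] and traces [Go] were known only for $\gamma=3$, where the kinetic equation is local. Talamini [T1, T2], building on [AMT], proved both for strictly hyperbolic genuinely nonlinear 2×2 systems. His hypotheses exclude vacuum and involve all entropies, not only the weak ones.

*Uniqueness.* The solution $S_tV$ is unique among solutions of small variation [Br, BG]. Chen, Krupa and Vasseur [CKV], using [GKV], proved uniqueness among bounded solutions having the *Strong Trace Property* of [LV]. This requires that along every Lipschitz curve $x(t)$,
$$\int_0^T\sup_{0<y<1/n}|U(t,x(t)\pm y)-U_\pm(t)|\,dt\to0 .$$
Chen, Faile and Krupa [CFK] made the stability quantitative under the same assumption.

The Strong Trace Property is not known for general entropy solutions [KMOV], and it does not follow from the traces of [Go, T2]. Golding [Go] and Krupa [Kr] ask whether those weaker traces suffice. Krupa also shows that, for a nonconvex pressure and a single entropy inequality, uniqueness can fail if the trace assumption is dropped.

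### 1.3 New results

**Theorem 1 (boundary values).** *Let $\gamma>1$. An entropy solution of (1.1) on a bounded Lipschitz domain has a trace at $\mathcal H^1$-almost every boundary point. An entropy solution on $\{t>0\}$ belongs to $C([0,\infty);L^1_{\rm loc})$.*

**Theorem 2 (uniqueness for gas dynamics).** *Let $\gamma>1$ and let $\bar U$ be an interior point of $\mathcal K_M$. There are $\varepsilon,\Lambda,C>0$ such that, if $[V_0]\le\varepsilon$ and $U$ is any entropy solution on $\{t>0\}$ with values in $\mathcal K_M$, then for all $R,T>0$*
$$\|U(T)-S_TV_0\|_{L^1(-R,R)}\le C\sqrt{R+T}\;\|U(0)-V_0\|_{L^2(-R-\Lambda T,\,R+\Lambda T)}. \tag{1.2}$$
*Moreover, $S_tV_0$ is the only entropy solution with datum $V_0$, with values in any $\mathcal K_{M'}$.*

**Theorem 3 (general systems).** *Let $U_t+f(U)_x=0$ be a smooth, strictly hyperbolic, genuinely nonlinear 2×2 system on a rectangle in Riemann invariants about $\bar U$. Suppose it has a smooth uniformly convex entropy. There are $\delta,\varepsilon,\Lambda,C>0$ such that (1.2) holds whenever $[V_0]\le\varepsilon$ and $U\in C([0,\infty);L^1_{\rm loc})$ is a weak solution with $|U-\bar U|\le\delta$ that satisfies all convex entropy inequalities.*

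Continuity at positive times is automatic in Theorem 3, by [T1].

**Corollary 4.** *For (1.1) the following hold.*

(a) *Given $M,\rho_0>0$, there is $\varepsilon_*>0$ with the following property. Let $V$ be an entropy solution such that, for each $0\le t<T$, $V(t)$ takes values in $\mathcal K_M\cap\{\rho\ge\rho_0\}$, lies in $BV_{\rm loc}$, and has all jumps smaller than $\varepsilon_*$. Then every entropy solution with the same datum equals $V$ up to time $T$. The total variation may be large.*

(b) *Let $1<\gamma\le5/3$ and $[V_0]\le\varepsilon$, with $V_0=\bar U$ outside a bounded interval. Then the Lax–Friedrichs and Godunov approximations of [DCL, Ch] converge to $S_tV_0$ in $L^1_{\rm loc}$, without passing to a subsequence.*

For these schemes, uniform BV bounds can fail for hyperbolic systems [BBJ].

We do not prove the Strong Trace Property, which we bypass, or uniqueness for general $L^\infty$ data. Theorem 1 also gives no dimension bound for the exceptional set.

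### 1.4 Method and quoted tools

There are two main new ideas.

1. The kernel $\chi_V$ solves $(-\partial_\xi^2)^\lambda\chi_V=\text{const}$ on its support. This gives a second kinetic conservation law, supported where $\chi_V$ vanishes. Together the two laws force a half-plane Liouville theorem that tolerates vacuum (§§2–3). The reduction of traces to such a theorem follows [V2, T2].
2. In the relative entropy method, the shifts are usually Filippov solutions of an ODE, and this is where the Strong Trace Property enters. We build them instead from straight segments selected by blow-up (§5).

Weighted relative entropy with shifts is due to [LV, KV, GKV], and its combination with front tracking to [CKV]. The use of a quadratic bound on the shifts to control an $L^1$ error comes from [CFK].

Besides Lax's local theory and Glimm's interaction estimates (see [Br]), we quote three results.

**(CC)** [DP, DCL, Ch, LPT, LPS]. Suppose $U_n$ takes values in $\mathcal K_M$ and, for each smooth $g$, the productions $\mu_g$ of the $U_n$ are precompact in $H^{-1}_{\rm loc}$. Then $(U_n)$ is precompact in $L^1_{\rm loc}$.

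**(S)** [BC; Br, Ch. 8–9]. For data with small $[\,\cdot\,]$, the semigroup is Lipschitz in $t$ for the $L^1$ distance and satisfies $[S_tV]\le C[V]$. For step functions and short times it is given by Lax's Riemann solutions. For large $\Lambda$,
$$\|S_tV-S_tV'\|_{L^1(-R,R)}\le C\|V-V'\|_{L^1(-R-\Lambda t,R+\Lambda t)} .$$

**(T)** [T2]. Under the hypotheses of Theorem 3, $U$ has traces from both sides at almost every point of each Lipschitz graph $x=x(t)$. This is used only for Theorem 3.

## 2. The entropy kernel and the fractional Laplacian

Put $f_0=(1-\xi^2)^\lambda\mathbf 1_{(-1,1)}$, $f_1=\xi f_0$ and $r=\rho^\theta$. Then
$$\chi_V=c_\lambda r^{2\lambda}f_0\Big(\frac{\xi-u}r\Big),\qquad \psi_V=u\chi_V+\theta c_\lambda r^{2\lambda+1}f_1\Big(\frac{\xi-u}r\Big). \tag{2.1}$$
The Fourier transform $y=\hat f_0$ is a multiple of $|k|^{-\lambda-1/2}J_{\lambda+1/2}(|k|)$. It is smooth, and
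$$ky''+(2\lambda+2)y'+ky=0,\qquad |y|+|y'|\le C(1+|k|)^{-\lambda-1}. \tag{2.2}$$

Let $X$ be the Banach space of real functions supported in $[-M,M]$ that belong to

- $L^1\cap H^\lambda$, if $\lambda\le0$;
- $H^\alpha$, if $\lambda>0$, where we fix $\max(\lambda,\frac12)<\alpha<\lambda+\frac12$.

In the second case $X$ is an algebra of continuous functions, and $1/f$ is locally in $H^\alpha$ on $\{f\neq0\}$ for $f\in X$.

By (2.1) and (2.2), the maps $V\mapsto\chi_V$ and $V\mapsto\psi_V$ are continuous from $\mathcal K_M$ to $X$. At vacuum this holds because their norms are bounded by a positive power of $\rho$. Dilation and mollification show that
$$\chi_V\text{ and }\psi_V\text{ are limits in }X\text{ of functions in }C_c^\infty(I_V). \tag{2.3}$$

Since $2\lambda>-1$, the Fourier multiplier $|D|^{2\lambda}$ has a locally integrable symbol.

**Lemma 2.1.** *There is a positive multiple $L$ of $|D|^{2\lambda}$ such that, for every $V$,*
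$$L\chi_V=1\quad\text{and}\quad L\psi_V=\xi\qquad\text{on }I_V .$$

For $0<\lambda<1$ the underlying formulas are those of Getoor [Gt] and Dyda [Dy].

*Proof.* Let $F=|D|^{2\lambda}f_0$ and $G=k|k|^{2\lambda}y$, so that $\widehat{F'}=iG$. By (2.2),
$$(kG)''-(2\lambda+2)G'+kG=0\qquad\text{for }k\ne0 .$$
Both $G$ and $(kG)'$ are locally absolutely continuous, so this holds in $\mathcal D'(\mathbb R)$. Hence $(1-\xi^2)F''=(2\lambda+2)\xi F'$, and $F'=C(1-\xi^2)^{-\lambda-1}$ on $(-1,1)$.

Since $F'$ is odd, $F$ equals a constant $F_0$ on $(-1,1)$. By (2.3), $F_0\int f_0=\langle |D|^{2\lambda}f_0,f_0\rangle>0$.

On the Fourier side one checks that $(|D|^{2\lambda}f_1)'=(2\lambda+1)F+\xi F'$. So the odd distribution $|D|^{2\lambda}f_1$ equals $(2\lambda+1)F_0\,\xi$ on $(-1,1)$. Take $L=|D|^{2\lambda}/(c_\lambda F_0)$, and use (2.1) and $\theta(2\lambda+1)=1$. ∎

We write $\|f\|_L^2=\langle Lf,f\rangle$. This is a continuous positive definite quadratic form on $X$.

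**Lemma 2.2.** (a) *If $\lambda\le0$, then $L\chi_V$ and $L\psi_V$ are bounded functions, uniformly for $V\in\mathcal K_M$.*

(b) *Let $\lambda>0$ and $\omega\in C_c^\infty(-1,1)$. For $0<\delta\le1$ put $\omega_{\delta,\xi}=\delta^{-1}\omega((\cdot-\xi)/\delta)$. Then*
$$\chi_V(\xi)\Big(|\langle1-L\chi_V,\omega_{\delta,\xi}\rangle|+|\langle\mathrm{id}-L\psi_V,\omega_{\delta,\xi}\rangle|\Big)\le C_\omega\mathbf 1_{\{\operatorname{dist}(\xi,\partial I_V)<\delta\}} .$$

*Proof.* (a) The case $\lambda=0$ is trivial. For $\lambda<0$, $L$ is convolution with $C|\xi|^{2|\lambda|-1}$. Hölder's inequality with an exponent between $1/(2|\lambda|)$ and $1/|\lambda|$ shows that $Lf_0$ and $Lf_1$ are bounded. Now use (2.1).

(b) By Lemma 2.1, the left side vanishes unless $\xi\in I_V$ and $\operatorname{dist}(\xi,\partial I_V)<\delta$. In that case $\chi_V(\xi)\le C\delta^\lambda$. By (2.1) and (2.2), $|\hat\chi_V|+|\hat\psi_V|\le C|k|^{-\lambda-1}$. So the bracket is at most
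$$C+C\int|k|^{\lambda-1}|\hat\omega(\delta k)|\,dk\le C\delta^{-\lambda}.\qquad∎$$

## 3. A Liouville theorem in a half-plane

Let $H$ be an open half-plane in the $(t,x)$-plane, written as $H=\{r\tau+y\tau':r\in\mathbb R,\ y>0\}$. We take either $\tau=(1,s)$ and $\tau'=(0,\pm1)$, or $\tau=(0,1)$ and $\tau'=(\pm1,0)$. Writing $\tau=(\tau^t,\tau^x)$, put
$$h_V=\tau^x\chi_V-\tau^t\psi_V,\qquad \ell(\xi)=\tau^x-\tau^t\xi .$$
The support of $h_V$ is $\overline{I_V}$, so $V\mapsto h_V$ is injective. By Lemma 2.1 and (2.3),
$$\|h_V\|_L^2=\langle\ell,h_V\rangle. \tag{3.1}$$

**Proposition 3.1.** *Let $U:H\to\mathcal K_M$ be measurable and let $h\in X$. Suppose there is a Lipschitz map $\Phi:\bar H\to X$ with*
$$\Phi_x=\chi_U,\qquad\Phi_t=-\psi_U,\qquad\Phi(r\tau)=rh\quad(r\in\mathbb R).$$
*Then $U$ is a constant $A$, and $h_A=h$.*

For $P\in H$ write $I(P)=I_{U(P)}$, $\chi(P,\xi)=\chi_{U(P)}(\xi)$ and $v(P,\xi)=\theta\xi+(1-\theta)u(P)$, with $u=0$ at vacuum. Define distributions in $\xi$ by
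$$\Psi=x-\xi t-L\Phi,\qquad\tilde h=\ell-Lh .$$
With $\nabla=\nabla_{t,x}$, Lemma 2.1 gives
$$\nabla\Psi(P)=0\ \text{ on }I(P)\ \text{ for a.e. }P,\qquad\Psi(r\tau)=r\tilde h. \tag{3.2}$$
The main step is to prove
$$\langle\tilde h,h\rangle=0. \tag{3.3}$$

### 3.1 Identity (3.3) implies the proposition

Let $Y(r,y)=\langle\ell-2Lh,\ \Phi(r\tau+y\tau')-rh\rangle$. This function is Lipschitz and vanishes at $y=0$. Also $Y_y=\beta(U)$ for a continuous function $\beta$ on $\mathcal K_M$. By (3.1) and (3.3),
$$Y_r=\langle\ell-2Lh,\,h_U-h\rangle=\|h_U-h\|_L^2\ge0 .$$

Since $|Y|\le Cy$, the function $\|h_U-h\|_L^2$ is integrable on every strip $0<y<y_0$. By compactness of $\mathcal K_M$, $h=h_A$ for some $A$. By injectivity, $U(\cdot+r\tau)\to A$ in $L^1_{\rm loc}(\bar H)$ as $r\to\pm\infty$.

Hence $Y(r,y)\to\beta(A)y$ both as $r\to+\infty$ and as $r\to-\infty$. Being monotone in $r$, $Y$ is independent of $r$. Thus $h_U=h$ a.e., and $U=A$.

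### 3.2 A transport identity

**Lemma 3.2.** *Let $\phi\in W^{1,1}_{\rm loc}(\bar H)$ have boundary values $\phi(r\tau)=h_0r$, and let $b$ be Lipschitz on $\bar H$. Let $B\in C^1(\mathbb R^2)$, with $B$ and $\partial_2B$ bounded on each set $\mathbb R\times[-N,N]$. Suppose $h_0B(\phi,b)=0$ on $\partial H$. Then, after extension by zero outside $H$,*
$$\partial_t\big(B(\phi,b)\phi_x\big)-\partial_x\big(B(\phi,b)\phi_t\big)=\partial_2B(\phi,b)\,(b_t\phi_x-b_x\phi_t)\quad\text{in }\mathcal D'(\mathbb R^2).$$

*Proof.* For smooth $\phi$ this is Stokes' formula for the form $B(\phi,b)\,d\phi$, whose restriction to $\partial H$ vanishes. In general, approximate $\phi$ in $W^{1,1}_{\rm loc}(\bar H)$ by smooth functions with the same boundary values. ∎

We apply this with $\phi=\Phi(\cdot,\xi)$. The left side is then $n_t+(vn)_x$, where $n=B\chi$.

Suppose $h(\xi)\neq0$ and $0\le G\in C^1_c(\mathbb R)$. Then $G(\phi)\mathbf 1_H$ vanishes for all $t$ in some open interval. This is clear if $\partial H=\{t=0\}$. Otherwise, since $\phi_x\ge0$, either $\phi\ge th(\xi)$ throughout $H$ or $\phi\le th(\xi)$ throughout $H$. We then take $t$ large and of the appropriate sign.

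Consequently, if $B\ge0$ has $G(\phi)$ as a factor and $n_t+(vn)_x=e$, integration over trapezoids gives
$$\int_Qn\le C\int_{Q'}|e| \tag{3.4}$$
for every bounded $Q$ and some bounded $Q'$. Here $C$ and $Q'$ are uniform as long as $h(\xi)$ stays in a compact interval not containing $0$.

### 3.3 Proof of (3.3) for $\gamma\ge3$

Here $\lambda\le0$. By Fubini's theorem and Lemma 2.2(a), the following hold for a.e. $\xi$:

- $\phi=\Phi(\cdot,\xi)$ is in $W^{1,1}_{\rm loc}(\bar H)$, with boundary values $rh(\xi)$;
- $b=\Psi(\cdot,\xi)$ is Lipschitz, with boundary values $r\tilde h(\xi)$;
- $\chi\nabla b=0$ a.e.

Fix such a $\xi$ with $h(\xi)\ne0$, and take $B=G(\phi)\,(h(\xi)b-\tilde h(\xi)\phi)^2$. Then $e=0$. Since $G$ is arbitrary, (3.4) gives $h(\xi)b=\tilde h(\xi)\phi$ a.e. on the set $\{\chi(\cdot,\xi)>0\}$.

This set has positive measure, because $\phi$ is not constant. The $x$-derivatives of the two sides agree a.e. on it, so $0=\tilde h(\xi)\chi$ there. Hence $\tilde h(\xi)=0$. The bounded function $\tilde h$ therefore satisfies $\tilde hh=0$ a.e., which gives (3.3).

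### 3.4 Proof of (3.3) for $1<\gamma<3$

Now $\lambda>0$. The function $h$ is continuous and every $\Phi(\cdot,\xi)$ is Lipschitz. However, $\Psi(P)$ and $\tilde h$ are only distributions in $H^{-\lambda}_{\rm loc}$.

**Step 1.** *For a.e. $P$, both $\tilde h$ and $\Psi(P)$ vanish on $I(P)\cap\{h\ne0\}$.*

Let $\Psi^\delta$ and $\tilde h^\delta$ be the mollifications in $\xi$ at scale $\delta$. Fix a compact interval $J\subset\{h\neq0\}$ and a bounded set $Q\subset H$. Take $G=1$ on $\Phi(Q\times J)$. For $\xi\in J$, use Lemma 3.2 with $B=G(\phi)b$ and
$$b=|h(\xi)\Psi^\delta(\cdot,\xi)-\tilde h^\delta(\xi)\Phi(\cdot,\xi)| .$$
This $b$ vanishes on $\partial H$. The multiple of $\Phi$ does not contribute to the Jacobian, so Lemma 2.2(b) gives
$$|e|\le C\chi|\nabla\Psi^\delta|\le C\mathbf 1_{\{\operatorname{dist}(\xi,\partial I(P))<\delta\}} .$$
Integrating (3.4) over $J$, we get
$$\int_Q\int_J\chi\,|h\Psi^\delta-\tilde h^\delta\Phi|\le C\delta .$$

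Let $\delta\to0$. The function $\chi(P,\cdot)$ is smooth and positive on $I(P)$, and $X\subset H^\lambda$ is an algebra. So for a.e. $P$,
$$\langle\Psi(P),hg\rangle=\langle\tilde h,\Phi(P)g\rangle \tag{3.5}$$
for all $g\in X$ with compact support in $I(P)\cap\{h\neq0\}$.

Fix $g\in C_c^\infty(\{h\ne0\})$. Both sides of (3.5) are Lipschitz in $P$, so their $x$-derivatives agree a.e. on $\{P:\operatorname{supp}g\subset I(P)\}$. By (3.2), this says $\langle\tilde h,\chi(P,\cdot)g\rangle=0$ there.

Using a countable dense family of $g$, we obtain the claim for $\tilde h$. Then (3.5) gives the claim for $\Psi(P)$.

**Step 2: reduction to the zeros of $h$.**

Let $\nu$ be a weak limit, along a sequence $T\to\infty$, of the probability distributions of $U$ on $\{r\tau+y\tau':0<r<T,\ 0<y<1\}$. Since $\Phi(T\tau+y\tau')-\Phi(y\tau')=Th+O(1)$, we have
$$h=\int h_V\,d\nu(V).$$
By (2.3), it suffices to show that $\tilde h=0$ on $I_V$ for each $V\in\operatorname{supp}\nu$.

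Fix such a $V$. It is in the essential range of $U$, so Step 1 gives $\tilde h=0$ on $I_V\cap\{h\neq0\}$. If $\tau=(0,1)$, then $h=\int\chi_W\,d\nu(W)$ is positive on $I_V$, and we are done.

So let $\tau=(1,s)$, and let $\xi_0\in I_V$ be a zero of $h$. Put
$$n=\frac{\chi(\cdot,\xi_0)}{1+\Phi(\cdot,\xi_0)^2}\,\mathbf 1_H,\qquad v=v(\cdot,\xi_0).$$
Then $\int n\,dx\le\pi$ for a.e. $t$. For every bounded Lipschitz $b$, Lemma 3.2 gives
$$(bn)_t+(vbn)_x=n(b_t+vb_x). \tag{3.6}$$
On the strip $\Sigma=\{0<y<1\}$, the function $\Phi(\cdot,\xi_0)$ is bounded.

**Step 3.** *The point $\xi_0$ is the only zero of $h$ in $I_V$.*

Suppose $\xi_1$ is another, and take $b=\arctan\Phi(\cdot,\xi_1)$. The right side of (3.6) is
$$\theta(\xi_0-\xi_1)\,\frac{n\,\chi(\cdot,\xi_1)}{1+\Phi(\cdot,\xi_1)^2}.$$
It has one sign, and $\int|bn|\,dx$ is bounded in $t$. Hence it is integrable on $\mathbb R^2$.

Since $\Phi(\cdot,\xi_1)$ is also bounded on $\Sigma$, we get $\int_\Sigma\chi(\cdot,\xi_0)\chi(\cdot,\xi_1)<\infty$. Thus $\int\chi_W(\xi_0)\chi_W(\xi_1)\,d\nu(W)=0$. This contradicts $V\in\operatorname{supp}\nu$.

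**Step 4.** *The distribution $\tilde h$ vanishes near $\xi_0$.*

Choose $\delta_0\le1$ with $J_0=[\xi_0-\delta_0,\xi_0+\delta_0]\subset I_V$. Choose $\omega\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For an integer $k\ge0$ put
$$\varphi_\delta(\xi)=(\xi-\xi_0)^k\,\omega\Big(\frac{\xi-\xi_0}\delta\Big),\qquad b^\delta=\langle\Psi,\varphi_\delta\rangle,\qquad m=\langle\tilde h,\varphi_{\delta_0}\rangle .$$
On $I_V$, the distribution $\tilde h$ is supported at $\xi_0$. So it suffices to show $m=0$ for every $k$.

By Step 1, for a.e. $P$ with $\xi_0\in I(P)$, the number $b^\delta(P)$ is the same for all $\delta\le\min(\delta_0,\operatorname{dist}(\xi_0,\partial I(P)))$. Call it $b^0(P)$. By Lemma 2.2(b), $n|\nabla b^\delta|\le C\delta^{k+1}$.

Let $\beta_N:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-N,N]$ and to $1$ outside $[-2N,2N]$. Apply (3.6) to $\beta_N(b^\delta)$ and let $\delta\to0$. It follows that $\int\beta_N(b^0)\,n\,dx$ equals a constant $\epsilon_N$ for a.e. $t$. By dominated convergence, $\epsilon_N\to0$ as $N\to\infty$.

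Let $E=\{P\in\Sigma:J_0\subset I(P)\}$. On $E$, the function $n$ is bounded below by a positive constant, and (3.2) gives $b^0=b^{\delta_0}=mt+O(1)$. If $m\ne0$, then for each $N$ the section of $E$ at almost every large time has length at most $C\epsilon_N$.

So the open set $\{W:J_0\subset I_W\}$ is $\nu$-null. But it contains $V\in\operatorname{supp}\nu$. Hence $m=0$.

This proves (3.3) and Proposition 3.1. ∎

## 4. Proof of Theorem 1

**Traces.** Let $U$ be an entropy solution on a bounded Lipschitz domain $\Omega$. For convex $g$, test $\mu_g\le0$ with $\min\{1,(\operatorname{dist}(\cdot,\partial\Omega)/\delta-1)^+\}$. The gradients of these functions are bounded in $L^1$, so $\mu_g$ is a finite measure on $\Omega$. Taking differences, the same holds for all smooth $g$.

Thus $F_g=(\eta_g(U),q_g(U))$ has a bounded normal trace [An]:
$$\operatorname{div}(\mathbf 1_\Omega F_g)=\mu_g+\beta_g\,\mathcal H^1|_{\partial\Omega},\qquad\beta_g\in L^\infty .$$
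At $\mathcal H^1$-a.e. $P\in\partial\Omega$, the following hold for all monomials $g$:

- $\partial\Omega$ has a tangent line at $P$;
- $P$ is a Lebesgue point of the normal and of $\beta_g$;
- $|\mu_g|(\Omega\cap B_r(P))=o(r)$.

The last is the standard density theorem for a finite measure that does not charge $\partial\Omega$.

Fix such a $P$, and let $H$ be the tangent half-plane. Put $U^r=U(P+r\,\cdot)$. For polynomial $g$, the productions of $U^r$ tend to zero as measures on compact subsets of $H$, and they are bounded in $W^{-1,\infty}$. By Murat's lemma they tend to zero in $H^{-1}_{\rm loc}$. Uniform approximation extends this to all smooth $g$.

By (CC), every sequence $r\to0$ has a subsequence along which $U^r\to U^\infty$ in $L^1_{\rm loc}(H)$. For monomials $g$, the limit satisfies
$$\operatorname{div}\big(\mathbf 1_H\,(\eta_g,q_g)(U^\infty)\big)=\beta_g(P)\,\mathcal H^1|_{\partial H}. \tag{4.1}$$

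Monomials separate the points of $X$. So the bounded $X$-valued form $\chi_{U^\infty}dx-\psi_{U^\infty}dt$ is closed in $H$, and it has a Lipschitz potential $\Phi$ with $\Phi(0)=0$. By (4.1), $\Phi(r\tau)=rh$, where $h$ is determined by the numbers $\beta_g(P)$.

Proposition 3.1 shows that $U^\infty$ is a constant which does not depend on the subsequence. That constant is the trace at $P$.

**Time continuity.** Let $U$ be defined on $\{t>0\}$ and let $t_0\ge0$. Let $A(x)$ be the trace from above on $\{t=t_0\}$. Integrating the definition of the trace in $x$, and using Lebesgue points of $A$, we get
$$\frac1r\int_{t_0}^{t_0+r}\|U(t)-A\|_{L^1(-R,R)}\,dt\to0 .$$
Weak continuity gives $A=U(t_0)$. The same holds from below if $t_0>0$.

Let $\eta$ be the energy and let $0\le\zeta\in C^1_c(\mathbb R)$. The function $e(t)=\int\zeta\,\eta(U(t))\,dx$ satisfies $e'\le C$ in distributions, so it has one-sided essential limits. By the previous paragraph these equal $e(t_0)$ at every $t_0$. Hence $e$ is continuous.

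Since $\eta$ is strictly convex on $\mathcal K_M$, weak continuity of $U(t)$ and of $\eta(U(t))$ implies strong continuity. ∎

## 5. From traces to uniqueness

### 5.1 An abstract statement

Consider a 2×2 system $U_t+f(U)_x=0$ with an entropy pair $(\eta,q)$. Assume that $f,\eta,q$ are continuous on a compact set $\mathcal K$ and smooth near an interior point $\bar U$. Assume the system is strictly hyperbolic and genuinely nonlinear near $\bar U$. Put
$$\eta(U|V)=\eta(U)-\eta(V)-\nabla\eta(V)\cdot(U-V),$$
$$q(U;V)=q(U)-q(V)-\nabla\eta(V)\cdot(f(U)-f(V)),$$
$$Z(U,s;V)=q(U;V)-s\,\eta(U|V).$$
We assume that for $U\in\mathcal K$ and $V$ near $\bar U$,
$$C^{-1}|U-V|^2\le\eta(U|V)\le C|U-V|^2,\qquad|q(U;V)|\le C\eta(U|V). \tag{5.1}$$
In both applications this follows from Taylor's formula, strict convexity and compactness.

A *jump* is a triple $(U_-,U_+,s)$ with $U_\pm\in\mathcal K$ that satisfies the Rankine–Hugoniot condition and
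$$E:=s\big(\eta(U_+)-\eta(U_-)\big)-q(U_+)+q(U_-)\ge0 .$$
We allow $U_-=U_+$. For every $V$ we have $Z(U_+,s;V)=Z(U_-,s;V)-E$.

An *$i$-front* is a pair $(V_L,V_R)$ near $\bar U$ joined by one Lax shock or one rarefaction of family $i$. Its strength is $\sigma=\lambda_i(V_R)-\lambda_i(V_L)$, which is negative for shocks. Its nominal speed $\bar s$ is the Rankine–Hugoniot speed for a shock, and $\lambda_i(V_L)$ for a rarefaction.

Given a front, weights $a_L,a_R$, a jump and a speed $s'$, define
$$\mathcal R=\begin{cases}a_RZ(U_-,s';V_R)-a_LZ(U_-,s';V_L)-a_RE,&s'\le s,\\ a_RZ(U_+,s';V_R)-a_LZ(U_+,s';V_L)-a_LE,&s'\ge s.\end{cases}$$
This is the growth rate of the weighted relative entropy when the jump and the front leave one point with speeds $s$ and $s'$.

**Condition (D).** There are constants $0\le\kappa'\le\kappa$ and $\varepsilon_0,c,C>0$, and disjoint compact intervals $K_1<K_2$, with the following properties. First, $\lambda_i(V)\in K_i$ whenever $|V-\bar U|\le\varepsilon_0$. Second, put $w(\sigma)=\kappa\sigma^-+\kappa'\sigma^+$. Take any $i$-front within $\varepsilon_0$ of $\bar U$, any jump, and any $a_L,a_R\in[1,2]$ with $\log(a_L/a_R)=(-1)^{i-1}w(\sigma)$. Then:

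- for a shock front, some $s'\in K_i$ gives $\mathcal R\le-c|\sigma|(s'-\bar s)^2$;
- for a rarefaction front, $s'=\bar s$ gives $\mathcal R\le C\sigma^2$.

**Proposition 5.1.** *Assume (5.1) and (D). There are $\varepsilon,\Lambda,C>0$ such that (1.2) holds whenever $[V_0]\le\varepsilon$ and $U\in C([0,\infty);L^1_{\rm loc})$ is a $\mathcal K$-valued weak solution with these two properties:*

- *$\eta(U)_t+q(U)_x\le0$;*
- *$U$ has traces from both sides at a.e. point of every Lipschitz graph $x=x(t)$.*

The proof occupies the rest of this section. Take $\Lambda$ larger than the constants in (5.1) and (S), and such that $K_1,K_2\subset[-\Lambda,\Lambda]$.

Fix $R,T$ and $R'>R+\Lambda T$. Let $\phi(t,x)=\phi_0(|x|+\Lambda t)$, where $\phi_0$ is smooth and nonincreasing, equals $1$ up to $R+\Lambda T$, and equals $0$ beyond $R'$. Then $\phi_t+\Lambda|\phi_x|\le0$. Fix a small $\nu>0$.

### 5.2 Profiles and weights

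A *profile* is a step function $W$ whose discontinuities $x_1<\dots<x_N$ are fronts, with every rarefaction of strength at most $2\nu$.

Two fronts *approach* if the left one is a 2-front and the right one a 1-front, or if they have the same family and at least one is a shock. Let $Q$ be the sum of $|\sigma_j\sigma_k|$ over approaching pairs.

Suppose two adjacent approaching fronts, of strengths $\sigma,\sigma'$, are replaced by the waves of their Riemann problem. By Glimm's estimates, the changes in the total signed strengths of the two families have absolute values summing to at most $C_0|\sigma\sigma'|$. If $\sum|\sigma_k|$ is small, then $Q$ drops by at least $\frac12|\sigma\sigma'|$, and $\sum|\sigma_k|+2C_0Q$ does not increase. These estimates do not involve the speeds of the fronts.

Define a weight $a(y)$ by
$$\log a(y)=\sum_{\text{1-fronts right of }y}w(\sigma_k)+\sum_{\text{2-fronts left of }y}w(\sigma_k)+2\kappa C_0Q .$$
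Its ratios across fronts are those in (D). The function $w$ is subadditive and $\kappa$-Lipschitz. So when two approaching fronts at the same point are replaced as above, $a$ does not increase at any other point. Splitting a rarefaction changes neither $Q$ nor $a$.

To start, approximate $V_0$ by a step function with no larger variation. Solve its Riemann problems, split the rarefactions, and separate the fronts slightly. This gives profiles $W(0)$ with $[W(0)]\le C\varepsilon$ that tend to $V_0$ in $L^1_{\rm loc}$ as $\nu\to0$.

For small $\varepsilon$, all profiles obtained from $W(0)$ by the operations above satisfy $[W]\le C\varepsilon\le\varepsilon_0$ and $1\le a\le2$.

### 5.3 Moving the fronts

Fix the states of a profile, and let the positions vary in $\mathcal O=\{\mathbf x:x_1<\dots<x_N\}$. The function
$$F(t,\mathbf x)=\int\phi(t,y)\,a(y)\,\eta(U(t,y)|W(y))\,dy$$
is continuous on $[0,T]\times\bar{\mathcal O}$.

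Let $K\subset\mathbb R^N$ be the compact convex set of velocities with $s_k\in K_i$ for $i$-shocks and $s_k=\bar s_k$ for rarefactions. Put
$$\mathcal L(t,\mathbf x,\mathbf s)=c\sum_{\rm shocks}\phi(t,x_k)\,|\sigma_k|\,(s_k-\bar s_k)^2-C\nu .$$

**Lemma 5.2.** *Let $t_0<T$, $\mathbf x_0\in\mathcal O$ and $\epsilon>0$. There is a Lipschitz curve $\mathbf x:[t_0,t_1]\to\bar{\mathcal O}$ starting at $\mathbf x_0$, with $\dot{\mathbf x}\in K$ and $\mathbf x(t)\in\mathcal O$ for $t<t_1$, such that either $t_1=T$ or $\mathbf x(t_1)\in\partial\mathcal O$, and*
$$F(t_1,\mathbf x(t_1))+\int_{t_0}^{t_1}\mathcal L(t,\mathbf x,\dot{\mathbf x})\,dt\le F(t_0,\mathbf x_0)+\epsilon .$$

*Proof.* **Step 1: the exceptional set.** Extend $U$ by $\bar U$ to $t<0$. Put $U_k^r(\tau,y)=U(t+r\tau,x_k+ry)$ on the box $|\tau|<2$, $|y|<\Lambda+2$.

Regard each jump with $|s|\le\Lambda$ as the function equal to $U_-$ for $y<s\tau$ and to $U_+$ for $y>s\tau$. These functions form a compact subset $\mathcal J$ of $L^1$ of the box. Let $B_0=\{t=0\}$, and for $n\ge1$ let
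$$B_n=\Big\{(t,\mathbf x):\ \sum_k\operatorname{dist}(U_k^r,\mathcal J)\ge\tfrac1n\ \text{ for all }0<r\le\tfrac1n\Big\}.$$
These sets are closed, because translation is continuous in $L^1$.

Let $\Gamma$ be the set of Lipschitz curves $[t_0,T]\to\mathbb R^N$ starting at $\mathbf x_0$ with derivative in $K$. It is compact in the uniform norm.

Along any curve in $\Gamma$, the trace hypothesis shows that for a.e. $t$ each $U_k^r$ converges to a two-state function with speed $\dot x_k(t)$. This limit inherits the equation and the entropy inequality, so it lies in $\mathcal J$. Thus each curve in $\Gamma$ spends zero time in $B=\bigcup_nB_n$.

**Step 2: a thin open neighbourhood of $B$.** We claim that for each $\delta>0$ there is an open set $O\supset B$ in which *every* curve of $\Gamma$ spends time at most $\delta$. (Compare the notion of width in [ACP].)

It suffices to treat each $B_n$, with $\delta2^{-n-1}$ in place of $\delta$. If the claim failed for $B_n$, there would be curves $\mathbf x^j\to\mathbf x$ in $\Gamma$ such that the sets
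$$\{t:\operatorname{dist}((t,\mathbf x^j(t)),B_n)<1/j\}$$
have measure bounded below. Their upper limit has positive measure, and on it $(t,\mathbf x(t))\in B_n$. This contradicts Step 1.

**Step 3: a good direction outside $B$.** For $t<T$ and $\mathbf x\in\mathcal O$ put
$$\mathcal D(t,\mathbf x)=\inf_{\mathbf s\in K}\Big\{\liminf_{r\downarrow0}\frac{F(t+r,\mathbf x+r\mathbf s)-F(t,\mathbf x)}r+\mathcal L(t,\mathbf x,\mathbf s)\Big\}.$$
We claim that $\mathcal D<C_1$ everywhere, for some $C_1>0$ depending on the profile, and that $\mathcal D\le0$ outside $B$.

Let $0\le\omega\le1$ be smooth, equal to $1$ on $[-\Lambda,\Lambda]$, and supported in $(-\Lambda-1,\Lambda+1)$. For small $r$, the functions $a$ and $W$ do not change during $[t,t+r]$ at points where $\omega_*=1-\sum_k\omega((\cdot-x_k)/r)$ is nonzero.

Test the relative entropy inequalities with $\phi a\omega_*$. By (5.1), the terms containing derivatives of $\phi$ are nonpositive. After rescaling, the difference quotient of $F$ is therefore at most
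$$\sum_k\Big\{\Big[\int\phi\,\omega\,a\,\eta(U_k^r|W)\,dy\Big]_{\tau=0}^{\tau=1}-\int_0^1\!\!\int\phi\,\omega'\,a\,q(U_k^r;W)\,dy\,d\tau\Big\}. \tag{5.2}$$
In the $k$-th term, $a$ and $W$ jump along $y=s_k\tau$, and $\phi\to\phi(t,x_k)$ uniformly. The expression (5.2) is bounded, which proves the first claim.

If $(t,\mathbf x)\notin B$, there is one sequence $r\to0$ along which every $U_k^r$ converges to some $U_k^\infty\in\mathcal J$. For a test function $\zeta\ge0$ and a fixed state $V$, the functions
$$\tau\mapsto\int\zeta\,\eta(U_k^r(\tau)|V)\,dy-C_\zeta\tau$$
are nonincreasing. They converge in $L^1(-2,2)$ to a continuous function, so they converge at every $\tau$. Hence $\eta(U_k^r(\tau)|V)$ converges weak-* to $\eta(U_k^\infty(\tau)|V)$ for $\tau=0$ and $\tau=1$.

We may thus pass to the limit in (5.2). Direct evaluation gives $\sum_k\phi(t,x_k)\mathcal R_k$, where $\mathcal R_k$ is the rate for the $k$-th front, the jump $U_k^\infty$ and the speed $s_k$. Choose each $s_k$ by (D). Since the squared strengths of the rarefactions sum to at most $C\nu$, we get $\mathcal D\le0$.

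**Step 4: concatenation.** Consider Lipschitz curves on intervals $[t_0,t_1]\subset[t_0,T]$ that start at $\mathbf x_0$, have derivative in $K$, stay in $\mathcal O$ before $t_1$, and satisfy
$$F(t_1,\mathbf x(t_1))+\int_{t_0}^{t_1}\mathcal L\le F(t_0,\mathbf x_0)+\delta(t_1-t_0)+C_1\big|\{t\le t_1:(t,\mathbf x(t))\in O\}\big| .$$
Order them by extension. By continuity of $F$, every chain has an upper bound. So there is a maximal curve.

If $t_1<T$ and $\mathbf x(t_1)\in\mathcal O$, Step 3 extends this curve by a short segment. We use $\mathcal D<C_1$ if the endpoint lies in the open set $O$, and $\mathcal D<\delta$ otherwise. This contradicts maximality.

By Step 2, the total error is at most $\delta(T+C_1)$. Take $\delta$ small. ∎

### 5.4 Collisions

Apply Lemma 5.2 repeatedly, with $\epsilon=\nu2^{-n}$ at the $n$-th step.

A 1-front and a 2-front to its right move apart, because $K_1<K_2$. Adjacent rarefactions of one family also move apart. So if a step ends before $T$, two adjacent approaching fronts have met. We then do the following.

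1. Replace one such pair by the waves of its Riemann problem.
2. Split any rarefaction of strength greater than $2\nu$ into pieces of strength at most $\nu$.
3. Replace each position $x_k$ by $x_k+k\epsilon_n$, with $\epsilon_n>0$.

The first two operations do not increase $F$. We take $\epsilon_n$ so small that the third changes $F$, the positions, and $W$ in $L^1$ by at most $\nu2^{-n}$.

*The process reaches $T$ in finitely many steps.* The quantity $\sum_k(\sigma_k-\nu)^+$ increases by at most $C_0|\sigma\sigma'|$ in operation 1, and it decreases by more than $\nu$ at each splitting. The products $|\sigma\sigma'|$ have a finite sum, because of the decrease of $Q$. So there are finitely many splittings.

After the last splitting, the number of fronts cannot increase. If the process were infinite, that number would eventually be constant. From then on, every collision of fronts $j,j+1$ leaves a 1-front in place $j$ and a 2-front in place $j+1$.

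Choose a maximal block of consecutive indices $j=k,\dots,l-1$ such that fronts $j,j+1$ are replaced infinitely often. Eventually front $k$ is always a 1-front and front $l$ is always a 2-front. Then $x_l-x_k$ is positive and nondecreasing.

On the other hand, all positions converge, since the speeds are bounded and the displacements in operation 3 are summable. Each gap $x_{j+1}-x_j$ in the block vanishes infinitely often. So $x_l-x_k\to0$, a contradiction.

### 5.5 End of the proof of Proposition 5.1

Summing the estimates of Lemma 5.2 and using (5.1), we get
$$\|U(T)-W(T)\|^2_{L^2(-R,R)}+\int_0^T\sum_{\rm shocks}\phi(t,x_k)|\sigma_k|(\dot x_k-\bar s_k)^2\,dt\le C\mathcal E, \tag{5.3}$$
where $\mathcal E=\|U(0)-W(0)\|^2_{L^2(-R',R')}+\nu(1+T)$.

Next we use Bressan's error formula. By (S), the map $t\mapsto S_{T-t}W(t)\in L^1(-R,R)$ is Lipschitz between collisions. Its increment over $[t,t+r]$ is at most
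$$C\|W(t+r)-S_rW(t)\|_{L^1(|x|<R+\Lambda(T-t-r))}.$$
For a.e. $t$, as $r\to0$, a shock contributes at most $Cr\,\phi(t,x_k)|\sigma_k||\dot x_k-\bar s_k|+o(r)$ to this norm. A rarefaction contributes at most $Cr\sigma_k^2$.

Integrating in $t$, and using Cauchy–Schwarz and (5.3), we obtain
$$\|W(T)-S_TW(0)\|_{L^1(-R,R)}\le C\sqrt{T\mathcal E}+C\nu(1+T).$$
Also (5.3) gives $\|U(T)-W(T)\|_{L^1(-R,R)}\le C\sqrt{R\mathcal E}$. Let $\nu\to0$ and then $R'\downarrow R+\Lambda T$. This proves (1.2). ∎

## 6. Verification of Condition (D)

Estimates of this type were first proved in [GKV, CFK]. We give direct proofs of the forms we need.

By the reflection $x\to-x$, it suffices to treat 1-fronts. We divide the weights by $a_R$, and write them as $a_R=1$ and $a_L=1+kd$. Here $d$ is a size parameter comparable to $|\sigma|$, specified below, so $k$ is comparable to $\kappa$. We choose $\kappa$ large first and the neighbourhoods of $\bar U$ small afterwards.

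We count $(U_-,U_-,\lambda_1(U_-))$ as a degenerate 1-shock. For a 1-shock $(U_-,U_+,s)$, the choice $s'=s$ gives
$$\mathcal R=D:=Z(U_+,s;V_R)-(1+kd)\,Z(U_-,s;V_L).$$
If the jump is trivial, or is a 2-shock with $s\ge\lambda_1(U_-)$, we choose $s'=\lambda_1(U_-)$. Then $\mathcal R$ is at most the value of $D$ for the degenerate 1-shock. So for shock fronts the main task is to prove
$$D\le-c\,d\,(s-\bar s)^2. \tag{6.1}$$
We also use the identity
$$\nabla_VZ(U,s;V)=-\nabla^2\eta(V)\big(f(U)-f(V)-s(U-V)\big). \tag{6.2}$$

### 6.1 Gas dynamics

Take $\mathcal K=\mathcal K_M$, let $\eta$ be the energy, and put $\kappa'=0$. Let $\bar u$ and $\bar c$ be the velocity and sound speed of $\bar U$. Take $K_1=[-\Lambda_0,\bar u-\bar c/2]$ and $K_2=[\bar u+\bar c/2,\Lambda_0]$, with $\Lambda_0$ chosen below.

**Rarefaction fronts.** Let $V$ run along the rarefaction curve from $V_L$ to $V_R$. Then $\nabla^2\eta(V)\dot V$ is a left eigenvector of $f'(V)$, and its second component is $\dot u_V>0$. By (6.2), the derivative of $Z(U,\bar s;V)$ along the curve is
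$$-\dot u_V\big(\rho(u-u_V)^2+p(\rho)-p(\rho_V)-p'(\rho_V)(\rho-\rho_V)\big)+O(\sigma)\le C\sigma$$
for all $U\in\mathcal K_M$. Since $E\ge0$, integration gives $\mathcal R\le C\sigma^2$.

**The structure of jumps.** Regard $v=1/\rho$ as a decreasing, strictly convex function of $p$. Then
$$\eta(U|V)=\rho\Big(\tfrac12(u-u_V)^2+\int_{p_V}^p(v(z)-v(p))\,dz\Big),$$
$$q(U;V)=u\,\eta(U|V)+(u-u_V)(p-p_V).$$

For a nontrivial jump, the Rankine–Hugoniot condition excludes vacuum on both sides. The mass flux $j=\rho_\pm(u_\pm-s)$ is nonzero, and $u+p/j$ and $v+p/j^2$ take the same values on both sides. Hence the convex function
$$A(z)=v(z)-v_-+(z-p_-)/j^2$$
vanishes at $p_\pm$. Completing the square gives
$$Z(U_\pm,s;V)=j\Big(\tfrac12Y_V^2+\int_{p_V}^{p_\pm}A\Big),\qquad Y_V=u_--u_V+\frac{p_--p_V}j. \tag{6.3}$$

So $E\ge0$ leaves two possibilities:

- a 1-shock, with $j>0$, $p_+>p_-$ and $\lambda_1(U_+)\le s\le\lambda_1(U_-)$;
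- a 2-shock, its mirror image, with $j<0$ and therefore $s>u_-$.

In particular, the speeds of nontrivial jumps are bounded. Formula (6.3) also holds for degenerate 1-shocks, where $A$ has a double zero.

**Shock fronts.** Let $d=p_R-p_L>0$, and let $j_0$ be the mass flux of the front, so that $u_R=u_L-d/j_0$. Take $\varepsilon_0$ so small that $d\le k^{-2}$. Put
$$\tilde\eta=(1+kd)\,\eta(U_-|V_L)-\eta(U_-|V_R).$$

*Case 1: $\tilde\eta\ge d/k^2$.* Choose $s'=-\Lambda_0$, below all speeds of nontrivial jumps. If $\Lambda_0$ is large, then
$$\mathcal R\le-\Lambda_0d/k^2+Ckd\le-d .$$
This gives (D) with a small $c$.

*Case 2: $\tilde\eta<d/k^2$.* We have $\eta(U_-|V_L)-\eta(U_-|V_R)\ge-Cd(|U_--V_L|+d)$. Together with (5.1), this gives $|U_--V_L|\le C/k$. So for large $k$, the state $U_-$ is away from vacuum, and the speed $s'\le\lambda_1(U_-)$ chosen before (6.1) lies in $K_1$.

Put $\alpha=kj_0(u_--u_L)$ and $\beta=k(p_L-p_-)$. Since $v'(p_L)=-j_0^{-2}+O(d)$, Taylor expansion gives
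$$\frac{kj_0^2\,\tilde\eta}{\rho_-d}=\tfrac12(\alpha^2+\beta^2)-\alpha-\beta+O(1/k).$$
Thus $(\beta-1)^2\le2+O(1/k)$. For large $k$,
$$k(p_L-p_-)\le5/2. \tag{6.4}$$

We now prove (6.1). Let $Y=Y_{V_L}$ and $\Delta=1/j_0-1/j$, so that $Y_{V_R}=Y+d\Delta$. By (6.3),
$$\frac Dj=dY\Delta+\tfrac12d^2\Delta^2-\tfrac12kdY^2-\mathcal N+kd\int_{p_-}^{p_L}A, \tag{6.5}$$
where
$$\mathcal N=\int_{p_L}^{p_R}A-\int_{p_-}^{p_+}A .$$
Since $A\le0$ exactly on $[p_-,p_+]$, the quantity $\mathcal N$ is the integral of $|A|$ over the symmetric difference of $[p_L,p_R]$ and $[p_-,p_+]$.

Write $A(z)=\omega(z)(z-p_-)(z-p_+)$, where $2\omega(z)$ is a value of $v''$ at an intermediate point. Let $e=p_+-p_-$, and let $m$ be the distance between the midpoints of the two intervals. Since $\omega$ is bounded below, integrating the quadratic gives
$$\mathcal N\ge c\Big(dm^2+\tfrac1{12}(e-d)^2(2e+d)\Big)\ge\frac c6\,d\,\Pi,\qquad\Pi:=|p_--p_L|^2+|p_+-p_R|^2. \tag{6.6}$$

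The last term of (6.5) is nonpositive unless $p_L>p_+$. In that case put $b_\pm=p_L-p_\pm$, so that $0<b_+\le b_-$. Then
$$\int_{p_-}^{p_L}A\le\int_{p_+}^{p_L}A\le\big(1+O(1/k)\big)\,\omega(p_L)\,\frac{b_+b_-^2}3,\qquad\mathcal N\ge dA(p_L)=d\,\omega(p_L)\,b_+b_- .$$
By (6.4), the last term of (6.5) is at most $(\frac56+O(1/k))\mathcal N\le\frac9{10}\mathcal N$.

The flux $j$ is a smooth positive function of $(p_-,p_+)$ on the compact range considered. Hence $\Delta^2+(j-j_0)^2\le C\Pi$. From (6.5) and (6.6), for large $k$,
$$\frac Dj\le-\tfrac14kdY^2+\frac Ck\,d\,\Pi-\tfrac1{10}\mathcal N\le-c\,d\,(Y^2+\Pi).$$
Finally, $s=u_--jv_-$ and $\bar s=u_L-j_0v_L$, so $(s-\bar s)^2\le C(Y^2+\Pi)$. This proves (6.1), and hence (D).

### 6.2 General systems

Take $\mathcal K=\{|U-\bar U|\le\delta\}$ and $\kappa'=\kappa$. Let $K_i$ be the interval of radius $C\delta$ about $\lambda_i(\bar U)$. For small $\delta$, all nontrivial jumps are Lax shocks.

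Choose eigenvectors $r_1,r_2$ orthonormal for $\nabla^2\eta$, with $b:=\nabla\lambda_1\cdot r_1>0$. Put $l_1=\nabla^2\eta\,r_1$. Then $l_1\cdot f''(r_1,r_1)=b$. Unless stated otherwise, these objects are evaluated at $V_L$.

For $U=V_L+y$ with $y=y_1r_1+y_2r_2$, and for $s\in K_1$,
$$Z(U,s;V_L)=\tfrac12\sum_i(\lambda_i-s)y_i^2+O(|y|^3)\ge cy_2^2-C\delta|y|^2. \tag{6.7}$$

**Rarefaction fronts.** Let $V_R=V_L+dr_1+O(d^2)$. By (6.2),
$$Z(U,\bar s;V_R)-Z(U,\bar s;V_L)\le-\tfrac12b\,d\,y_1^2+Cd\big(|y_2||y|+\delta|y|^2\big)+Cd^2 .$$
Subtract $kd$ times (6.7). For $k$ large and then $\delta$ small, we get $\mathcal R\le Cd^2$.

**Shock fronts.** The 1-shocks with left state $V$ form a smooth family indexed by $e\ge0$. Their right states, speeds and entropy productions are
$$V-e\,r_1(V)+O(e^2),\qquad\lambda_1(V)-\tfrac12b(V)e+O(e^2),\qquad e^3\beta(V,e),$$
where $\beta$ is smooth and $\beta(V,0)=b(V)/12$. Let $d$ be the parameter of the front and $e$ that of the jump. Put $y=U_--V_L$ and $\Delta=(y,e-d)$.

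As a function of $(y,e)$, the quantity $D_0=Z(U_+,s;V_R)-Z(U_-,s;V_L)$ vanishes together with its gradient at $(0,d)$. We can write $D_0=-E+d\cdot G$, where
$$G(y,e,d)=\frac{Z(U_-,s;V_R)-Z(U_-,s;V_L)}d$$
is smooth. By (6.2), $G(y,e,0)=l_1\cdot(f(U_-)-f(V_L)-sy)$. The quadratic part of this function at the origin is
$$-\tfrac12by_1^2+\tfrac12b\,e\,y_1+O(|y_2||y|).$$

Along the segment from $(0,d)$ to $(y,e)$, the second coordinate $e_t$ satisfies $(1-t)d\le e_t\le d+|e-d|$. Differentiating $E=e^3\beta$ therefore gives
$$\nabla^2E(\Delta,\Delta)\ge\big(\tfrac12b-C\delta\big)e_t(e-d)^2-C\delta d|\Delta|^2 .$$
Taylor's formula with integral remainder now yields
$$D_0\le-\tfrac12bd\Big(y_1^2-y_1(e-d)+\tfrac13(e-d)^2\Big)+Cd\big(|y_2||y|+\delta|\Delta|^2\big).$$

The quadratic form in the large parentheses is positive definite. Subtract $kd$ times (6.7). For $k$ large and then $\delta$ small, we get $D\le-cd|\Delta|^2$. Since $|s-\bar s|\le C|\Delta|$, this proves (6.1), and hence (D).

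## 7. Proofs of Theorems 2 and 3 and Corollary 4

**Theorem 2.** Estimate (1.2) follows from Theorem 1, Proposition 5.1 and §6.1.

Now let $U$ be any entropy solution whose datum takes values in $\mathcal K_M$. Choose a smooth convex $g\ge0$ that vanishes exactly on $[-M,M]$. Then $|q_g(U)|\le C\eta_g(U)$ and $\eta_g(U(0))=0$. Time continuity and the entropy inequality, integrated over cones, give $\eta_g(U)=0$. So $U$ takes values in $\mathcal K_M$, and uniqueness follows from (1.2). ∎

**Theorem 3.** Combine (T), Proposition 5.1 and §6.2. ∎

**Corollary 4(a).** Let $U$ be another entropy solution with the same datum. As above, it takes values in $\mathcal K_M$.

Apply Theorem 2 in $\mathcal K_{M+1}$. Cover $\mathcal K_M\cap\{\rho\ge\rho_0\}$ by finitely many balls with centres $\bar U_i$ and radii $\varepsilon_i/4$, where $\varepsilon_i$ is the constant for $\bar U_i$. Let $\varepsilon_*=\min\varepsilon_i/4$, and let $\Lambda$ be the largest of the corresponding speeds.

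Suppose $U=V$ on the section of the cone $|x|\le R-\Lambda t$ at some time $t_*<T$. Each point of this section has a relative neighbourhood on which $V(t_*)$ has variation less than $\varepsilon_*$. Extended by constants, this restriction is an admissible datum $V_0$ in Theorem 2. By (1.2), $U$ and $V$ both equal the same semigroup solution in the triangle above that neighbourhood.

By compactness, $U=V$ in the cone for a short time after $t_*$. Time continuity then gives $U=V$ in the cone up to time $T$. Since $R$ is arbitrary, the claim follows. ∎

**Corollary 4(b).** By [DCL, Ch], the approximations stay in some $\mathcal K_M$. Moreover, every sequence with mesh tending to zero has a subsequence converging a.e. to a weak solution with datum $V_0$.

Both schemes alternate exact Riemann solutions with cell averages, and $\eta_g$ is convex when $g$ is convex [LPT]. By Jensen's inequality, the limits are entropy solutions. By Theorem 2, they all equal $S_tV_0$. ∎
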